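\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand*{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}

\title[Direct classification of quasi-free flows]{Direct classification of the quasi-free flows on the Cuntz algebra $\mathcal{O}_2$}
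\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the quasi-free flows on $\cO_2$ with rationally independent parameters of the same sign are classified, up to cocycle conjugacy, by the inverse temperature of their KMS state. Neagu proved this for generic parameters. Our argument covers all of them, and it uses neither crossed products nor any classification theorem.
\end{abstract}

\maketitle

\section*{Introduction}

A flow on a $\Cs$-algebra models the time evolution of a quantum system, and its KMS states model thermal equilibrium \cite{BR}. The temperatures at which equilibrium occurs are unchanged by cocycle conjugacy, so one may ask how much of the flow they remember. The general classification theory does not answer this directly. It deals with flows having the Rokhlin property \cite{KishFlows,SzaFlows}, and on a unital algebra such flows have no KMS states at nonzero inverse temperature.

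The basic test case is the quasi-free flow on $\cO_2=\Cs(s_1,s_2)$ given by
\[\alpha^L_t(s_k)=e^{itL_k}s_k,\qquad L=(L_1,L_2)\in\R^2.\]
Suppose that $L_1$ and $L_2$ are rationally independent. When their signs differ, Kishimoto showed that all the resulting flows are cocycle conjugate \cite{Kish02}. When their signs agree, there is exactly one KMS state \cite{Evans}, and its inverse temperature $\beta=\beta(L)$ is the real solution of
\[e^{-\beta L_1}+e^{-\beta L_2}=1.\]
Kishimoto asked in \cite{Kish02} whether this number determines the flow (see also \cite[Problem LV]{STW}). Neagu proved that it does for a generic set of ratios $L_2/L_1$ \cite[Theorem A]{Neagu}. The purpose of this article is to give an elementary proof of that theorem, which also removes the genericity assumption.

\begin{introtheorem}[Theorem \ref{thm: Classif}]\label{thm: A}
Let $L,L'\in\R^2$ be such that $L_2/L_1$ and $L_2'/L_1'$ are positive and irrational. Then $\alpha^L$ and $\alpha^{L'}$ are cocycle conjugate if and only if $\beta(L)=\beta(L')$.
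\end{introtheorem}

The proof in \cite{Neagu} goes through the dual flow. It establishes equivariant $\cZ$-stability and the dual Rokhlin property for rational ratios, using the theory of strongly outer automorphisms, and transfers them to generic ratios by Baire's theorem. It then applies Szab\'o's classification of Rokhlin flows \cite[Theorem C]{SzaFlows}, which rests on the classification of $KK$-contractible $\Cs$-algebras, and returns to $\cO_2$ by Takai duality.

We need none of these steps. Instead, we show that both flows are cocycle conjugate to $\alpha^L\otimes\alpha^{L'}$, in the spirit of R{\o}rdam's proof of Elliott's theorem $\cO_2\otimes\cO_2\cong\cO_2$ \cite{Ror94}. After rescaling time, we may take $\beta(L)=1$. A standard intertwining argument then reduces Theorem \ref{thm: A} to the next two statements, in which $L_2/L_1$ is irrational and $e^{-L_1}+e^{-L_2}=1$.

\begin{introtheorem}[Theorem \ref{thm: Existence}]\label{thm: B}
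If $e^{-L_1'}+e^{-L_2'}=1$, then $(\cO_2,\alpha^{L'})$ embeds unitally and equivariantly into the central sequence algebra of $(\cO_2,\alpha^L)$.
\end{introtheorem}

\begin{introtheorem}[Theorem \ref{thm: HalfFlip}]\label{thm: C}
The flow $\alpha^L$ has approximately inner half-flip.
\end{introtheorem}

The main point is that irrationality can be used directly. By the renewal theorem, any two diagonal projections of the same KMS measure are equivalent through an almost invariant partial isometry (Lemma \ref{lemma: Matching}). Irrationality also supplies an almost invariant path of unitaries (Lemma \ref{lemma: Path}), which takes the place of $K$-theory. The first fact gives invariant Rokhlin towers for the canonical endomorphism of $\cO_2$, and Theorems \ref{thm: B} and \ref{thm: C} follow by applying one formula to these towers.

Several of the tools are borrowed, although we prove what we need. Building towers for the shift out of fermions goes back to Bratteli, Kishimoto, R{\o}rdam and St{\o}rmer \cite{BKRS}, and absorbing a small remainder into a tower is a method of Kishimoto \cite{Kish95,KishShifts}. The formula is a version of the stability argument of Herman--Ocneanu \cite{HO}, applied to Cuntz algebras as in \cite{Ror93}. The case $L'=L$ of Theorem \ref{thm: B} comes from \cite[Proposition 3.2]{Kish02} (see \cite[Lemma 3.3]{Neagu}), and the intertwining is Szab\'o's equivariant form \cite{SzaSSA} of an argument of Effros and Rosenberg \cite{ER}. Beyond the basic properties of $\cO_2$, the construction of the cocycle conjugacy quotes only the classical renewal theorem.

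\section{Preliminaries}

All $\Cs$-algebras are unital and all tensor products are minimal. A tensor product of algebras with flows carries the product flow.

\subsection{Sequence algebras}

Let $\gamma$ be a flow on $B$. For $x\in B$ and $E\in\R$, put
\[d_E(x)=\max_{|t|\leq1}\|\gamma_t(x)-e^{itE}x\|,\qquad d(x)=d_0(x).\]
We say that $x$ has \emph{frequency} $E$ if $d_E(x)=0$, and that $x$ is \emph{fixed} if $d(x)=0$.

Consider the bounded sequences $(x_n)$ in $B$ with $\sup_n\|\gamma_t(x_n)-x_n\|\to0$ as $t\to0$. These include all bounded sequences with $d_E(x_n)\to0$. We write $B_\infty$ for the algebra of such sequences modulo null sequences. It contains $B$ as the constant sequences, and $\gamma$ extends to a flow on it. By equicontinuity,
\[d_E([(x_n)])=\limsup_{n\to\infty}d_E(x_n).\]
By polar decomposition, a unitary in $B_\infty$ lifts to a sequence of unitaries. Thus an almost invariant unitary in $B_\infty$ yields almost invariant unitaries in $B$.

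\subsection{Cocycle conjugacy}

Flows $\alpha$ on $A$ and $\gamma$ on $B$ are \emph{cocycle conjugate} if there are an isomorphism $\varphi\colon A\to B$ and a continuous family of unitaries $c_t\in B$ with $c_{s+t}=c_s\gamma_s(c_t)$ and $\varphi\circ\alpha_t=\Ad(c_t)\circ\gamma_t\circ\varphi$.

\begin{defn}[cf.\ \cite{SzaSSA}]
A flow on a separable $\Cs$-algebra $D$ has \emph{approximately inner half-flip} if there are unitaries $w_n\in D\otimes D$ such that $d(w_n)\to0$ and $w_n(x\otimes1)w_n^*\to1\otimes x$ for all $x\in D$.
\end{defn}

The two propositions below are known, and we include their short proofs.

\begin{prop}[cf.\ {\cite[Section 2]{SzaSSA}}]\label{prop: Absorption}
Let $\alpha$ and $\sigma$ be flows on separable $\Cs$-algebras $A$ and $D$, with $D$ nuclear. Suppose that $\sigma$ has approximately inner half-flip and that there is a unital equivariant $*$-homomorphism $\theta\colon D\to A_\infty\cap A'$. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\sigma$.
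\end{prop}

\begin{proof}
Put $(B,\gamma)=(A\otimes D,\alpha\otimes\sigma)$ and identify $A$ with $A\otimes1$. The formula $\pi(x\otimes y)=\theta(x)(1\otimes y)$ defines a unital equivariant $*$-homomorphism $D\otimes D\to B_\infty\cap A'$, and
\[\pi(w_n)^*(a\otimes x)\pi(w_n)\to a\theta(x)\in A_\infty,\qquad a\in A,\ x\in D.\]
Lifting $\pi(w_n)$, we find unitaries $v\in B$ for which $d(v)$, $\|[v,a]\|$ and $\operatorname{dist}(v^*bv,A)$ are arbitrarily small, for any finitely many $a\in A$ and $b\in B$.

Let $(a_j)$ and $(b_j)$ be dense sequences in $A$ and $B$. Inductively choose unitaries $v_n\in B$ and elements $a_{n,1},\ldots,a_{n,n}\in A$ so that, with $V_n=v_1\cdots v_n$,
\begin{itemize}
\item $d(v_n)<2^{-n}$ and $\|V_n^*b_jV_n-a_{n,j}\|<2^{-n}$ for $j\leq n$;
\item $v_n$ commutes up to $2^{-n}$ with $a_1,\ldots,a_n$ and with all $a_{l,j}$, $l<n$.
\end{itemize}
Then $\varphi=\lim_n\Ad(V_n)|_A$ is an isometric $*$-homomorphism. It is onto because $\|\varphi(a_{n,j})-b_j\|\leq2^{1-n}$. The cocycles $V_n\gamma_t(V_n^*)$ converge uniformly on compact sets to a cocycle $c_t$, and $\varphi\circ\alpha_t=\Ad(c_t)\circ\gamma_t\circ\varphi$.
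\end{proof}

\begin{prop}\label{prop: KMS}
For $\beta\in\R\setminus\{0\}$, the existence of a $\beta$-KMS state is invariant under cocycle conjugacy.
\end{prop}

\begin{proof}
Let $c$ be a cocycle for $\gamma$. If $\phi$ is a smooth probability density supported close to $0$, then $x=\int\phi(s)c_s\,ds$ is invertible. The function $t\mapsto c_t\gamma_t(x)=\int\phi(s-t)c_s\,ds$ is smooth, and hence so is its absolute value $\gamma_t(|x|)$. With $w=x|x|^{-1}$, the cocycle $w^*c_t\gamma_t(w)$ is therefore smooth. So $\Ad(c_t)\circ\gamma_t$ is conjugate to a flow whose generator differs from that of $\gamma$ by an inner derivation. By Araki's perturbation theorem \cite[Corollary 5.4.5]{BR}, the $\beta$-KMS states of such a flow are in bijection with those of $\gamma$.
\end{proof}

\section{Properties of quasi-free flows}

Until the final theorem, we fix $(A,\alpha)=(\cO_2,\alpha^L)$, put $p_k=e^{-L_k}$, and assume that
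\[p_1+p_2=1\qquad\text{and}\qquad L_2/L_1\notin\mathbb{Q}.\]
A \emph{Cuntz pair} in $B$ is a pair $a=(a_1,a_2)$ of isometries with $a_1a_1^*+a_2a_2^*=1$. Recall that $\cO_2$ is nuclear and universal for these relations \cite{Cuntz}. So a Cuntz pair with frequencies $L_1',L_2'$ is the same thing as a unital equivariant $*$-homomorphism from $(\cO_2,\alpha^{L'})$. Each Cuntz pair defines a unital endomorphism
\[\lambda_a(x)=a_1xa_1^*+a_2xa_2^*.\]
For the pair $(s_1,s_2)$, in $A$ or in $A_\infty$, we simply write $\lambda$.

For a word $\nu=\nu_1\cdots\nu_n$ in the letters $1,2$, let $s_\nu=s_{\nu_1}\cdots s_{\nu_n}$ and $p_\nu=p_{\nu_1}\cdots p_{\nu_n}$. Then $s_\nu s_\mu^*$ has frequency $\log(p_\mu/p_\nu)$. The elements $s_\nu s_\mu^*$ with $\mu,\nu$ of length $n$ are matrix units for a subalgebra $\cF_n=M_2^{\otimes n}$, which commutes with $\lambda^n(A_\infty)$. In this picture, the inclusion $\cF_n\subseteq\cF_{n+1}$ is $x\mapsto x\otimes1$, while $\lambda(x)=1\otimes x$. Put $\cF=\bigcup_n\cF_n$.

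\subsection{Cylinder sets}

Let $X=\{1,2\}^{\mathbb{N}}$ and let $[\nu]\subseteq X$ be the cylinder of sequences beginning with $\nu$. We regard $C(X)$ as a subalgebra of $A$ via $1_{[\nu]}=s_\nu s_\nu^*$, and we equip $X$ with the product measure $m([\nu])=p_\nu$. Long cylinders have uniformly small measure, so the measures of the clopen subsets of a clopen set $V$ are dense in $[0,m(V)]$.

Let $N(r)$ be the number of words with $p_\nu\geq r$, including the empty word. Then $N(r)=1+N(r/p_1)+N(r/p_2)$ for $0<r\leq1$. So $Z(t)=e^{-t}N(e^{-t})$ is locally bounded, vanishes for $t<0$, and satisfies
\[Z(t)=e^{-t}+p_1Z(t-L_1)+p_2Z(t-L_2),\qquad t\geq0.\]
Since $L_2/L_1$ is irrational, the renewal theorem \cite[Section XI.1]{Feller} says that such a function converges to $\kappa=(p_1L_1+p_2L_2)^{-1}$ as $t\to\infty$. That is,
\begin{equation}\label{eq: Renewal}
N(r)\sim\kappa/r\qquad\text{as }r\to0.
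\end{equation}
It follows that the number of words with $p_\nu>r$ has the same asymptotics.

The next proof uses Kakutani's splitting procedure \cite{Kakutani}, also known as Tunstall's algorithm. Its analysis by renewal theory is well established (see \cite{Janson}).

\begin{lemma}\label{lemma: Matching}
Let $U,V\subseteq X$ be nonempty clopen sets, $E=\log(m(U)/m(V))$, and $\eps>0$. Then there is $x\in A$ with $x^*x=1_U$, $xx^*=1_V$ and $d_E(x)<\eps$.
\end{lemma}

\begin{proof}
Partition $U$ into $n_0$ cylinders, called roots. Repeatedly split a piece $[\nu]$ of largest measure into its two children $[\nu1]$ and $[\nu2]$. Stop when there are $n$ pieces, and let $r_n$ be the largest of their measures, so that $r_n\to0$. The $n-n_0$ cylinders that have been split have measure at least $r_n$, and they include every subcylinder of a root with measure greater than $r_n$. Applying \eqref{eq: Renewal} inside each root gives
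\[n\sim\kappa\,m(U)/r_n.\]

For large $n$ all roots have been split, so every piece has measure in $[pr_n,r_n]$, where $p=\min(p_1,p_2)$. Fix $\tau\in[p,1]$ and $k\in\{1,2\}$. If $\tau\leq p_k$, then every split cylinder $[\nu]$ satisfies $p_{\nu k}\geq\tau r_n$. If $\tau>p_k$, then by \eqref{eq: Renewal} the number that do is asymptotic to $np_k/\tau$. Of the children counted in this way for $k=1,2$, exactly $n-2n_0$ have themselves been split, and the rest are pieces. Hence the proportion of pieces with measure at least $\tau r_n$ converges to
\[G(\tau)=\min(1,p_1/\tau)+\min(1,p_2/\tau)-1.\]
The function $G$ is a decreasing homeomorphism $[p,1]\to[0,1]$, and the convergence is uniform by monotonicity. If the $j$-th largest piece has measure $\tau_jr_n$, then the proportion is at least $j/n$ at $\tau_j$ and less than $j/n$ beyond $\tau_j$. So $G(\tau_j)-j/n\to0$, and this piece has measure
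\[(1+o(1))\,G^{-1}(j/n)\,\kappa\,m(U)/n,\]
uniformly in $1\leq j\leq n$.

Now partition both $U$ and $V$ into $n$ pieces in this way, and list them as $[\mu^1],\ldots,[\mu^n]$ and $[\nu^1],\ldots,[\nu^n]$ by decreasing measure. Then $\log(p_{\mu^j}/p_{\nu^j})\to E$ uniformly in $j$. The summands of $x=\sum_js_{\nu^j}s_{\mu^j}^*$ have orthogonal supports and orthogonal ranges, so $x$ is as required for large $n$.
\end{proof}

Let $z$ be the canonical unitary generator of $C(\T)$, which we equip with the trivial flow.

\begin{lemma}\label{lemma: Path}
For every $\eps>0$, there is a continuous path of unitaries from $z\otimes1$ to $1$ in $C(\T)\otimes A$ along which $d\leq\eps$.
\end{lemma}

\begin{proof}
The unitaries of $C(\T)\otimes C(X)$ form an abelian group of fixed elements. Those that can be joined to $1$ by a path as in the statement form a subgroup $\mathcal{N}$, because multiplying by a fixed unitary does not change $d$. Put $z_\nu=1+(z-1)\otimes1_{[\nu]}$.

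Suppose that $[\mu]$ and $[\nu]$ are disjoint and $|\log(p_\mu/p_\nu)|\leq\eps/2$. Then $x_\phi=(\cos\phi)s_\mu+(\sin\phi)s_\nu$ is an isometry with $d(x_\phi x_\phi^*)\leq\eps/2$. The path $1+(z-1)\otimes x_\phi x_\phi^*$, $0\leq\phi\leq\pi/2$, shows that $z_\mu\equiv z_\nu$ modulo $\mathcal{N}$.

List all cylinders by decreasing measure. By \eqref{eq: Renewal}, the $n$-th has measure asymptotic to $\kappa/n$, so the ratios of consecutive measures tend to $1$. In particular, consecutive cylinders are eventually not nested, and hence disjoint. So all but finitely many $z_\nu$ lie in a single class $\chi$ modulo $\mathcal{N}$. As $z_\nu=z_{\nu1}z_{\nu2}$, we get $\chi=\chi^2$, and $\chi$ is trivial. Finally, $z\otimes1$ is the product of the $z_\nu$ over all words of any given length, so it belongs to $\mathcal{N}$.
\end{proof}

\subsection{Rokhlin towers}

\begin{defn}
Projections $f,g$ are \emph{bases of $K$-towers} for a Cuntz pair $a$ if
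\begin{equation}\label{eq: Towers}
\sum_{j=0}^{K-1}\lambda_a^j(f)+\sum_{j=0}^{K}\lambda_a^j(g)=1.
\end{equation}
\end{defn}

The projections in \eqref{eq: Towers} are automatically orthogonal. Applying $\lambda_a$ to \eqref{eq: Towers} and subtracting gives
\begin{equation}\label{eq: Return}
\lambda_a^K(f)+\lambda_a^{K+1}(g)=f+g.
\end{equation}

\begin{prop}\label{prop: Towers}
Let $\eps>0$. For every sufficiently large prime $K$, there are a fixed unitary $W\in A_\infty$ with $\|W-1\|<\eps$ and fixed projections $f,g\in A_\infty$ such that
\begin{enumerate}[label=\textit{(\roman*)}]
\item $f,g$ are bases of $K$-towers for $(Ws_1,Ws_2)$;\label{item: Towers}
\item each of $f,g$ is equivalent, through a fixed partial isometry, to a projection represented by a sequence in $\cF$.\label{item: Core}
\end{enumerate}
\end{prop}

\begin{proof}
We first build one tower with a small remainder. Identify $\cF_n$ with the operators on the exterior algebra $\Lambda\mathbb{C}^n$, letting a word $\nu$ correspond to the wedge product, in increasing order, of the basis vectors $\delta_j$ with $\nu_j=2$. Operators which preserve degree are fixed. The creation operators $\ell(\xi)=\xi\wedge\cdot$ satisfy $\|\ell(\xi)\|=\|\xi\|$ and
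\[\ell(\delta_j)=(e_{11}-e_{22})^{\otimes(j-1)}\otimes e_{21}.\]
Put $q(\xi)=\ell(\xi)\ell(\xi)^*$, and let $\xi\mapsto\xi^+$ be the shift $\delta_j\mapsto\delta_{j+1}$. Then $\ell(\xi^+)=(e_{11}-e_{22})\otimes\ell(\xi)$, so $q(\xi^+)=\lambda(q(\xi))$. Also, $q(\delta_j)\in C(X)$ is the indicator function of the sequences with $j$-th letter $2$.

The vectors
\[\xi_{j,n}=n^{-1/2}\sum_{l=0}^{n-1}\delta_{j+lK},\qquad1\leq j\leq K,\]
are orthonormal. They satisfy $\xi_{j,n}^+=\xi_{j+1,n}$ for $j<K$, and $\|\xi_{K,n}^+-\xi_{1,n}\|\to0$. Choose unitaries $R_n$ on $\mathbb{C}^{nK}$ with $R_n\delta_j=\xi_{j,n}$ for $j\leq K$. The induced unitaries $\Lambda R_n\in\cF_{nK}$ are fixed, and they conjugate $q(\delta_j)$ to $q(\xi_{j,n})$. Let $\pi$ be conjugation by $[(\Lambda R_n)]$ on $A_\infty$. Then $\lambda$ permutes $\pi(q(\delta_1)),\ldots,\pi(q(\delta_K))$ cyclically. Hence it permutes the projections $\pi(1_{[\nu]})$, for $\nu$ of length $K$, by rotating the word $\nu$.

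As $K$ is prime, rotation acts freely on the nonconstant words. Let $U$ be the union of the cylinders of the two constant words, and let $V$ be a union of one cylinder from each other orbit. With $e_0=\pi(1_U)$ and $e_1=\pi(1_V)$, we have
\[\lambda(e_0)=e_0,\qquad e_0+\sum_{j=0}^{K-1}\lambda^j(e_1)=1.\]
Moreover, $m(U)=p_1^K+p_2^K$ is smaller than $m(V)=(1-m(U))/K$ for large $K$. Choose nonempty clopen sets $V_n\subseteq V$ with $m(V_n)\to m(U)$. Lemma \ref{lemma: Matching} gives a fixed partial isometry in $A_\infty$ from $1_U$ to $[(1_{V_n})]$. Its image $y$ under $\pi$ satisfies $y^*y=e_0$ and $yy^*\leq e_1$. Put $f=e_1-yy^*$, and note that both $e_0$ and $f$ are represented by sequences in $\cF$.

We now absorb the remainder $e_0$ into a second tower. Let $y_j=\lambda^{j-1}(y)$ for $1\leq j\leq K$. The fixed partial isometries $e_0,y_1,\ldots,y_K$ have common support $e_0$, and their ranges are orthogonal with sum
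\[P=1-\sum_{j=0}^{K-1}\lambda^j(f).\]
They form an orthonormal basis of their span $H$, with inner product given by $x^*x'=\langle x',x\rangle e_0$. Left multiplication identifies the span of $HH^*$, which has unit $P$, with $\mathcal{B}(H)$.

Let $S$ be the unitary on $H$ which fixes $e_0$ and sends $y_j$ to $y_{j+1}$, with indices modulo $K$. Then $S$ agrees with $\lambda$ on the orthogonal complement of $y_K$. The vectors
\[\eta_0=e_0,\qquad\eta_l=K^{-1/2}\sum_{j=1}^Ke^{-2\pi ijl/K}y_j\quad(1\leq l\leq K)\]
form an orthonormal basis with $S\eta_l=e^{2\pi il/K}\eta_l$. Define $C_0\eta_l=e^{2\pi il/(K+1)}\eta_l$. Then $\|C_0-S\|\leq2\pi/K$, and the $C_0$-orbit of
\[\zeta=(K+1)^{-1/2}\sum_{l=0}^K\eta_l=(K+1)^{-1/2}(e_0+K^{1/2}y_K)\]
is an orthonormal basis. Conjugate $C_0$ by the plane rotation taking $\zeta$ to $y_K$, whose angle is at most $K^{-1/2}$. We obtain a unitary $C$ and an orthonormal basis $x_0,\ldots,x_K$ such that
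\[\|C-S\|\leq2\pi/K+2K^{-1/2},\qquad x_K=y_K,\qquad Cx_j=x_{j+1}\quad(j<K).\]

Put $W=CS^*+1-P$ and $g=x_0x_0^*$. Then $\|W-1\|<\eps$ for large $K$, and \ref{item: Core} holds because $x_0^*x_0=e_0$. For $a=(Ws_1,Ws_2)$ we have $\lambda_a=\Ad(W)\circ\lambda$. If $j<K$, then $x_j\perp y_K$, so $W\lambda(x_j)=WSx_j=x_{j+1}$. Hence $\lambda_a^j(g)=x_jx_j^*$ for $0\leq j\leq K$, and these projections add up to $P$. As $W$ acts trivially on $1-P$, we also have $\lambda_a^j(f)=\lambda^j(f)$ for $j<K$. This proves \ref{item: Towers}.
\end{proof}

\section{Classification}

We begin with the formula which turns towers into intertwining unitaries. Let $a$ and $b$ be Cuntz pairs with frequencies $L_1,L_2$ in a $\Cs$-algebra $B$ with a flow $\gamma$, and put
\[T(x)=b_1xa_1^*+b_2xa_2^*.\]
This linear isometry commutes with $\gamma$ and satisfies
\[T(x)^*T(x)=\lambda_a(x^*x),\qquad T(x)T(x)^*=\lambda_b(xx^*),\qquad T(x)a_k=b_kx.\]
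Suppose that $w_1,w_2$ are fixed partial isometries whose supports are bases of $K$-towers for $a$, and whose ranges are bases of $K$-towers for $b$. Put $w=w_1+w_2$ and $e=w^*w$. By \eqref{eq: Return}, $T^K(w_1)+T^{K+1}(w_2)$ is a partial isometry with the same support and range as $w$. Thus there is a unique unitary $h\in eBe$ with
\begin{equation}\label{eq: Holonomy}
T^K(w_1)+T^{K+1}(w_2)=wh,
\end{equation}
and $h$ is fixed.

\begin{lemma}\label{lemma: Gluing}
In this situation, suppose that there are unitaries
\[h=h_0,h_1,\ldots,h_{K-1}=e\]
in $eBe$ with $\|h_{j-1}-h_j\|\leq\eps$ and $d(h_j)\leq\eps$. Then there is a unitary $v\in B$ with $d(v)\leq\eps$ and $\|va_k-b_kv\|\leq\eps$ for $k=1,2$.
\end{lemma}

\begin{proof}
Put
\[v=\sum_{j=0}^{K-1}T^j(wh_j)+T^K(w_2).\]
By \eqref{eq: Towers}, the supports of the summands are fixed projections adding up to $1$, and so are their ranges. Hence $v$ is a unitary with $d(v)\leq\eps$. By \eqref{eq: Holonomy},
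\[T(v)-v=\sum_{j=1}^{K-1}T^j\bigl(w(h_{j-1}-h_j)\bigr).\]
By the same orthogonality, this has norm at most $\eps$. Now multiply on the right by $a_k$.
\end{proof}

Our first application recovers Kishimoto's central embedding from \cite{Kish02}.

\begin{prop}\label{prop: Central}
There are unital endomorphisms $\theta_n$ of $A$ such that, for all $x,y\in A$,
\[\|[\theta_n(x),y]\|\to0\qquad\text{and}\qquad\max_{|t|\leq1}\|\alpha_t(\theta_n(x))-\theta_n(\alpha_t(x))\|\to0.\]
\end{prop}

\begin{proof}
Let $u\in\cF_2$ be a fixed unitary. We claim that there are unitaries $v_n\in A$ with
\begin{equation}\label{eq: Inner}
d(v_n)\to0\qquad\text{and}\qquad v_ns_kv_n^*\to us_k,\quad k=1,2.
\end{equation}
Given $\eps>0$, take $K,W,f,g$ from Proposition \ref{prop: Towers} with $\pi/(K-1)<\eps$. Applying $\lambda^{K+2}$ to $W,f,g$ preserves \ref{item: Towers}, so we may assume that they lie in $M=\lambda^{K+2}(A_\infty)$. This algebra commutes with $\cF_{K+2}$.

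Put $a_k=Ws_k$ and $b_k=ua_k$, so that $T(x)=u\lambda_a(x)$. The algebra $M$ is invariant under $\lambda_a$, and $\lambda_b=\lambda_a$ on $M$. We may therefore take $w_1=f$ and $w_2=g$. Let $u_j=u\lambda(u)\cdots\lambda^{j-1}(u)\in\cF_{j+1}$. Since $W$ commutes with $\cF_{K+2}$, induction gives $T^j(x)=u_j\lambda_a^j(x)$ for $x\in M$ and $j\leq K+1$. Hence
\[h=u_K\lambda_a^K(f)+u_{K+1}\lambda_a^{K+1}(g).\]
The two projections are orthogonal and commute with the matrices $u_K,u_{K+1}$, so $h$ has finite spectrum. By functional calculus, there are fixed unitaries $h_j$ as in Lemma \ref{lemma: Gluing}, with steps at most $\pi/(K-1)$. We obtain a unitary $v\in A_\infty$ with $d(v)\leq\eps$ and $\|vs_k-us_kv\|\leq3\eps$. Lifting $v$ and letting $\eps\to0$ proves \eqref{eq: Inner}.

Now take $u=\sum_{j,k}s_js_ks_j^*s_k^*$, for which $us_k=\lambda(s_k)$. Then $v_nyv_n^*\to\lambda(y)$ for all $y\in A$. Define $\theta_n(s_k)=v_n^*s_k$. As $s_ky=\lambda(y)s_k$, we have
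\[\|[\theta_n(s_k),y]\|\leq\|v_n^*\lambda(y)-yv_n^*\|\to0.\]
Also $d_{L_k}(\theta_n(s_k))\leq d(v_n)\to0$. Both conclusions thus hold for $x=s_1,s_2$, and therefore for all $x\in A$.
\end{proof}

Together with Lemma \ref{lemma: Matching}, this gives Theorem \ref{thm: B}.

\begin{theorem}\label{thm: Existence}
If $e^{-L_1'}+e^{-L_2'}=1$, then there is a unital equivariant $*$-homomorphism $(\cO_2,\alpha^{L'})\to(A_\infty\cap A',\alpha)$.
\end{theorem}

\begin{proof}
Given $\eps>0$, partition $X$ into clopen sets $V_1,V_2$ with $|\log m(V_k)+L_k'|<\eps/2$. Lemma \ref{lemma: Matching}, with $U=X$ and $V=V_k$, gives a Cuntz pair $(t_1,t_2)$ in $A$ with $d_{L_k'}(t_k)<\eps$. For large $n$, the pair $(\theta_n(t_1),\theta_n(t_2))$ satisfies the same estimate and commutes up to $\eps$ with any prescribed finite subset of $A$. Letting $\eps\to0$ along increasing finite sets with dense union, we get a Cuntz pair with frequencies $L_1',L_2'$ in $A_\infty\cap A'$.
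\end{proof}

In the second application of Lemma \ref{lemma: Gluing}, we do not need to compute $h$, since Lemma \ref{lemma: Path} provides a path in advance.

\begin{theorem}\label{thm: HalfFlip}
The flow $\alpha$ has approximately inner half-flip.
\end{theorem}

\begin{proof}
Let $\eps>0$ and take the path from Lemma \ref{lemma: Path}. For all large $K$, it contains points
\[z\otimes1=\omega_0,\omega_1,\ldots,\omega_{K-1}=1\]
with $\|\omega_{j-1}-\omega_j\|\leq\eps$. Choose such a $K$, together with $W,f,g$, as in Proposition \ref{prop: Towers}. In $B=(A\otimes A)_\infty$, consider the Cuntz pairs $a_k=Ws_k\otimes1$ and $b_k=1\otimes Ws_k$.

The flip on $\cF_n\otimes\cF_n$ is implemented by the fixed unitary $\sum_{\mu,\nu}s_\mu s_\nu^*\otimes s_\nu s_\mu^*$, where $\mu$ and $\nu$ have length $n$. By \ref{item: Core} of Proposition \ref{prop: Towers}, there are therefore fixed partial isometries $w_1,w_2\in B$ from $f\otimes1$ to $1\otimes f$ and from $g\otimes1$ to $1\otimes g$. Let $h\in eBe$ be the fixed unitary given by \eqref{eq: Holonomy}.

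The maps $x\mapsto\theta_n(x)\otimes1$ asymptotically commute with each element of $A\otimes A$. Fix a sequence representing $h$. A sufficiently fast subsequence of these maps then defines a unital equivariant $*$-homomorphism $\theta\colon A\to B$ whose image commutes with $h$, and hence with $h^*$ and $e$. So there is a unital equivariant $*$-homomorphism
\[\rho\colon C(\T)\otimes A\to eBe,\qquad\rho(z\otimes1)=h,\quad\rho(1\otimes x)=e\theta(x).\]
Lemma \ref{lemma: Gluing}, with $h_j=\rho(\omega_j)$, gives a unitary $v\in B$ such that $d(v)\leq\eps$ and
\[\|v(s_k\otimes1)-(1\otimes s_k)v\|\leq3\eps,\qquad k=1,2.\]
Lifting $v$ and letting $\eps\to0$ completes the proof.
\end{proof}

We can now deduce Theorem \ref{thm: A}.

\begin{theorem}\label{thm: Classif}
Let $L,L'\in\R^2$ be such that $L_2/L_1$ and $L_2'/L_1'$ are positive and irrational. Then $\alpha^L$ and $\alpha^{L'}$ are cocycle conjugate if and only if $\beta(L)=\beta(L')$.
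\end{theorem}

\begin{proof}
By \cite{Evans}, $\alpha^L$ has a $\beta$-KMS state exactly when $\beta=\beta(L)$. The condition is therefore necessary by Proposition \ref{prop: KMS}.

Conversely, suppose that $\beta(L)=\beta(L')=\beta$. This number is nonzero, and replacing $L,L'$ by $\beta L,\beta L'$ applies the same change of time to both flows. So we may assume that $\beta=1$. By Theorem \ref{thm: HalfFlip}, $\alpha^{L'}$ has approximately inner half-flip. By Theorem \ref{thm: Existence}, it embeds into the central sequence algebra of $(\cO_2,\alpha^L)$. Proposition \ref{prop: Absorption} shows that $\alpha^L$ is cocycle conjugate to $\alpha^L\otimes\alpha^{L'}$. By symmetry, $\alpha^{L'}$ is cocycle conjugate to $\alpha^{L'}\otimes\alpha^L$, and the two product flows are conjugate by the flip.
\end{proof}

\begin{rmk}
For positive irrational ratios, the regularity results on $\cO_2$ in \cite[Theorems B and C]{Neagu} also hold without genericity. Theorem \ref{thm: Existence} with $L'=(\log2,\log2)$ gives a fixed unital copy of $M_{2^\infty}$, and hence of $\cZ$, in $A_\infty\cap A'$. So $\alpha^L$ is equivariantly $\cZ$-stable by Proposition \ref{prop: Absorption}. Taking $u=\sum_ke^{itL_k}s_ks_k^*$ in \eqref{eq: Inner} shows that each $\alpha^L_t$ is approximately inner through almost invariant unitaries. By \cite[Corollary 3.8]{CNS}, this is equivalent to the Rokhlin property of the dual flow. We do not treat the corresponding results of \cite{Neagu} for $\cO_n$ with $n\geq3$.
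\end{rmk}

\begin{rmk}
Crossed products are unchanged by cocycle conjugacy and by rescaling time. By Theorem \ref{thm: Classif}, the algebras $\cO_2\rtimes_{\alpha^L}\R$ with $L_2/L_1$ positive and irrational are therefore all isomorphic. For generic ratios, the work of Dean \cite{Dean} and Robert \cite{Robert} identifies them with the stabilised Razak--Jacelon algebra $\mathcal{W}\otimes\mathcal{K}$. Hence this identification holds for every positive irrational ratio, a point left open in the discussion preceding \cite[Problem LV]{STW}.
\end{rmk}

\end{document}
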